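\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}{Hypothesis}[section]
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\avg}{\operatorname*{avg}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Floc}{\mathcal{F}_{\mathrm{loc}}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\m}{\mathbf{m}}
\title{Nash's theorem without positivity: Heat-kernel estimates for higher-order operators in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study real operators in divergence form, of arbitrary order and with bounded measurable coefficients, whose forms control the Dirichlet integral. These operators obey no maximum principle and their heat kernels may change sign. We prove that, in every dimension, they nevertheless satisfy the estimates of De Giorgi, Nash and Aronson at large scales: H\"older regularity, Gaussian upper bounds, and matching lower bounds in the diffusive region. The coefficients may be non-symmetric and time-dependent, and ellipticity is assumed only in the form of G\r{a}rding's inequality. The proof is given under three abstract hypotheses, which also cover manifolds and graphs with Gaussian or sub-Gaussian geometry. For these operators we remove the exponentially growing factor from the estimates of Davies and of Randles and Saloff-Coste. On graphs we extend the stability of heat-kernel estimates to conductances of either sign.
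\end{abstract}

\noindent{\small\bf Mathematics Subject Classification:} Primary 35K08; Secondary 35K25, 35B65, 39A12\\

\noindent{\small\bf Keywords:} Heat kernel estimates, De Giorgi--Nash theory, higher-order operators, signed conductances.

\section{Introduction}

E. B. Davies \cite{Davies1995} showed how to estimate the heat kernel of a higher-order elliptic operator whose coefficients are merely measurable, and E. Randles and L. Saloff-Coste \cite{RS} carried his method over to semi-elliptic operators. To describe the outcome, fix positive integers $\m=(m_1,\dots,m_d)$ and put
\[
R(\xi)=\sum_{j=1}^d\xi_j^{2m_j},\qquad \mu=\sum_{j=1}^d\frac1{2m_j},\qquad R^{\#}(x)=\sup_\xi\{x\cdot\xi-R(\xi)\}.
\]
If $H$ is a self-adjoint operator in divergence form on $\R^d$ which is comparable to $R(D)$, and if $\mu<1$, then its heat kernel satisfies
\begin{equation}\label{eq:RS}
|K_H(t,x,y)|\le \frac{C}{t^{\mu}}\exp\left(-ctR^{\#}\left(\frac{x-y}{t}\right)+Mt\right).
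\end{equation}
Two things limit this estimate. The first is the restriction on the dimension. In the elliptic case it can be relaxed to $\mu\le1$ \cite{AMT,ER}, but no further \cite{Mazya,Davies1997}. The second is the factor $e^{Mt}$, which leaves \eqref{eq:RS} without content for large $t$. It can be removed by scaling when $H$ has no lower-order terms, but in general $\|e^{-tH}\|_{1\to1}$ can be unbounded in $t$ even though $H\ge0$ \cite{DaviesLong}.

Neither limitation is present for real operators of second order, by the theorems of De Giorgi, Nash, Moser and Aronson \cite{DeGiorgi,Nash,Moser,Aronson}. That theory has been taken to its natural geometric generality on manifolds \cite{Grigoryan,SC} and on graphs \cite{Delmotte,BB}. Its proofs depend on positivity. They truncate a solution, or take its powers or its logarithm, and it is the Markov property of the form that permits this.

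Consider now the operator
\begin{equation}\label{eq:example}
H=\Delta^2-\operatorname{div}(a(x)\operatorname{grad}),
\end{equation}
where $a$ is a real, bounded, measurable and uniformly positive matrix. It satisfies \eqref{eq:RS} in every dimension \cite{AQ}. When $a$ is constant, the Fourier transform shows that $K_H$ resembles a Gaussian for large $t$, although it changes sign for every $t$. For general $a$ and $d\ge3$, both theories fail to apply. The homogeneous order which governs large times is $d/2>1$, out of reach of Davies' method, and there is no Markov property. The same difficulty arises for the operator
\begin{equation}\label{eq:signed}
Hf(x)=\sum_y c(x,y)(f(x)-f(y))
\end{equation}
on a graph as soon as some of the conductances $c(x,y)$ are negative, as happens in difference schemes of high accuracy. The results we know for such operators assume translation invariance \cite{Thomee,DSC,RSconv,ARV}, periodicity \cite{NS} or regularity of the coefficients \cite{Widlund,Street}. We therefore ask: Do the estimates of Nash and Aronson really need positivity?

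We show that, at large scales, they do not. It is enough that $H$ be real and local, and that its form be comparable to the reference form of the underlying space. For \eqref{eq:example}, with $S(\xi)=|\xi|^2+R(\xi)$, we obtain
\[
|K_H(t,x,y)|\le C\min\{t^{-\mu},t^{-d/2}\}\exp\left(-ctS^{\#}\left(\frac{x-y}{t}\right)\right)
\]
for all $t>0$. We also prove that $K_H(t,x,y)\ge ct^{-d/2}$ when $|x-y|\le\sqrt t$ and $t$ is large, and that $\|e^{-tH}\|_{1\to1}\to1$ as $t\to\infty$. Thus positivity, absent at every finite time, is recovered in the limit. The general results are Theorems \ref{thm:Holder} and \ref{thm:Main}. They allow any order, any dimension, and non-symmetric coefficients that are measurable in space and time. They are specialized to semi-elliptic operators in Theorem \ref{thm:PDE}, and to \eqref{eq:signed} in Theorem \ref{thm:graph}, which holds on every graph of bounded degree whose random walk has Gaussian or sub-Gaussian estimates.

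The proof supplies a substitute for the composition $F(u)$. We split a solution $u$, up to an error of small energy, into a slowly varying part $v$ and a part $w$ which is very small in $L^2$ but may carry much of the energy. The function $F(v)+F'(v)w$ then obeys the chain rule up to an error which vanishes at large scales, and this is enough to run De Giorgi's iteration. The construction is modelled on the oscillating test functions of Murat and Tartar \cite{MT}, and it is suggested by the Beurling--Deny criterion \cite{Ouhabaz}, by which a real local form on $H^1$ generates a positive semigroup. We pass from the limit to finite scales by compactness, in the manner of Avellaneda and Lin \cite{AL}. The cutoff functions are those of Barlow and Bass \cite{BB}, and their use in Davies' method follows Murugan and Saloff-Coste \cite{MSC}.

\section{Preliminaries}

Let $X$ be a metric space with a Borel measure $dx$. We write $|x-y|$ for the distance and assume that each ball $B(x,r)$ has finite positive measure $V(x,r)$. All functions are real-valued, $L^2_{\mathrm{loc}}$ is the space of functions square-integrable on balls, and $\avg_B$ denotes the average over $B$.

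By a \emph{gradient} on $X$ we mean a linear map $\nabla:\Floc\to L^2_{\mathrm{loc}}(X;\R^N)$, defined on a subspace of $L^2_{\mathrm{loc}}$, together with an algebra $\C\subseteq\Floc$ of multipliers. We require that $\C$ contain the constants and be stable under composition with smooth functions, that $\phi$ and $\nabla\phi$ be bounded for $\phi\in\C$, and that $\C\Floc\subseteq\Floc$. We also require that
\[
\F=\{f\in\Floc:\|f\|_2^2+\|\nabla f\|_2^2<\infty\}
\]
be a separable Hilbert space, dense in $L^2$. There are three examples to keep in mind.
\begin{itemize}
\item[(E)] $X=\R^d$, $\C=C_b^\infty$ and $\nabla f=(\partial^\alpha f)_{0<|\alpha:\m|\le1}$, where $|\alpha:\m|=\sum\alpha_j/m_j$.
\item[(M)] $X$ is a complete Riemannian manifold of bounded geometry, $\C=C_b^\infty$, and $\nabla f$ lists the covariant derivatives of $f$ of orders $1,\dots,m$ in a measurable orthonormal frame.
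\item[(G)] $X$ is an infinite connected graph of bounded degree with counting measure, $\C=\ell^\infty$, and $\nabla f(x)$ lists the differences $f(y)-f(x)$ for $y$ within $k_0$ steps of $x$. We divide the graph distance by $k_0+1$.
\end{itemize}

\section{Fundamental hypotheses}

The first hypothesis says that $\nabla$ has finite range and is a derivation up to quadratic errors. It holds in all three examples, by the formulas of Leibniz, Fa\`a di Bruno and Taylor.

\begin{hypothesis}\label{hyp:calculus}
If $f$ is constant on the $1$-neighborhood of a Borel set, then $\nabla f=0$ on that set. For $\phi\in\C$ and $f\in\Floc$,
\begin{equation}\label{eq:Leibniz}
|\nabla(\phi f)-\phi\nabla f-f\nabla\phi|\le C_0|\nabla\phi||\nabla f|.
\end{equation}
There is an integer $m\ge2$ such that, if $\Phi$ is smooth and $|\nabla\phi|\le1$,
\begin{equation}\label{eq:chain}
|\nabla\Phi(\phi)-\Phi'(\phi)\nabla\phi|\le C_0|\nabla\phi|^2\max\{|\Phi^{(k)}(s)|:2\le k\le m,\ |s-\phi|\le1\}.
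\end{equation}
\end{hypothesis}

The second hypothesis consists of the geometric conditions of the Markov theory.

\begin{hypothesis}\label{hyp:geometry}
For all $x$ and $r>0$, $V(x,2r)\le C_0V(x,r)$. There are $\beta\ge2$ and $\theta\in(0,1]$ such that the following hold for all $x\in X$ and $r\ge1$.
\begin{enumerate}
\item For $f\in\Floc$,
\[
\inf_{c\in\R}\int_{B(x,r)}|f-c|^2\le C_0r^\beta\int_{B(x,C_0r)}|\nabla f|^2.
\]
\item There is $\chi\in\C$ with $1_{B(x,r)}\le\chi\le1_{B(x,2r)}$ and $|\nabla\chi|\le C_0r^{-\theta}$ such that, for $1\le s\le r$ and $f\in\Floc$,
\[
\int f^2|\nabla\chi|^2\le C_0(s/r)^{2\theta}\int_{B(x,C_0r)}\left(|\nabla f|^2+s^{-\beta}f^2\right).
\]
\end{enumerate}
\end{hypothesis}

When $\beta=2$ and $\theta=1$, the second condition only asks that $|\nabla\chi|\le C/r$, and such functions exist in all three examples. So the hypothesis holds in (E), and it holds in (M) and (G) under volume doubling and the usual Poincar\'e inequality. Graphs with $\beta>2$ are discussed in Section \ref{sec:graphs}.

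\begin{hypothesis}\label{hyp:Garding}
The real $N\times N$ matrix $A(t,x)$ is measurable on $\R\times X$ and has norm at most $C_0$. For some $\kappa\in(0,1]$ and almost every $t$, the form
\[
Q_t(f,g)=\int A(t,x)\nabla f\cdot\nabla g\,dx
\]
satisfies $Q_t(f,f)\ge\kappa\|\nabla f\|_2^2$ for all $f\in\F$.
\end{hypothesis}

The matrix $A$ need not be symmetric or pointwise positive. The three hypotheses are in force from now on, with $C_0\ge3$. Unless we say otherwise, the positive constants $c$ and $C$ depend only on $C_0,m,\beta,\theta$ and $\kappa$. We fix $\nu$ such that $V(x,r')\le C(r'/r)^\nu V(x,r)$ for $r'\ge r$.

Given $r\ge1$, let $\{x_i\}$ be a maximal $r$-separated set, and let $\chi_i$ be the function that Hypothesis \ref{hyp:geometry} attaches to $B(x_i,r)$. Any fixed dilates of these balls have bounded overlap. Put
\[
\pi_i=\frac{\chi_i}{\sum_j\chi_j},\qquad M_rf=\sum_if_i\pi_i,\qquad f_i=\frac{\int f\pi_i}{\int\pi_i}.
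\]

\begin{lemma}\label{lem:partition}
\begin{enumerate}
\item Let $\phi=\sum a_i\pi_i$, where all but finitely many $a_i$ are equal and $|a_i-a_j|\le\lambda$ whenever $|x_i-x_j|<4r$. Then $\phi\in\C$, $|\nabla\phi|\le C\lambda r^{-\theta}$ and, for $1\le s\le r$,
\begin{equation}\label{eq:CS}
\int f^2|\nabla\phi|^2\le C\lambda^2(s/r)^{2\theta}\int_\Omega\left(|\nabla f|^2+s^{-\beta}f^2\right),
\end{equation}
where $\Omega$ is the $Cr$-neighborhood of $\{x_i:a_i\ne0\}$.
\item The operator $M_r$ is a self-adjoint contraction of $L^2$ with values in $\F$, and
\[
\|f-M_rf\|_2\le Cr^{\beta/2}\|\nabla f\|_2,\qquad \|\nabla M_rf\|_2\le C\min\{\|\nabla f\|_2,r^{-\beta/2}\|f\|_2\}.
\]
If $V(\cdot,r)\ge V_0$ on the support of $f$, then $\|M_rf\|_2\le CV_0^{-1/2}\|f\|_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $j\sim i$ when $|x_i-x_j|<4r$. We have $\pi_i=\chi_i\Theta(\sum_{j\sim i}\chi_j)$, where $\Theta$ is smooth and equals $1/s$ for $s\ge1$. Hence $\pi_i\in\C$ and $|\nabla\pi_i|\le C\sum_{j\sim i}|\nabla\chi_j|$ by Hypothesis \ref{hyp:calculus}. On $B(x_i,r)$,
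\[
\nabla\phi=\sum_{j\sim i}(a_j-a_i)\nabla\pi_j .
\]
The first item follows by summing over $i$. The same identity applies to $M_rf$. Moreover $\int|\nabla\pi_j|^2\le Cr^{-\beta}V(x_j,r)$ and $\int\pi_j\ge cV(x_j,r)$. Bounding $|f_i-f_j|$ either by the Poincar\'e inequality or by $|f_i|+|f_j|$ gives the estimate for $\nabla M_rf$. The remaining estimates follow from $|f-M_rf|^2\le\sum\pi_i|f-f_i|^2$ and $|M_rf|^2\le\sum\pi_if_i^2$.
\end{proof}

Taking $a_i\in\{0,1\}$ and $r=h/C$, we obtain for each ball $B(x,\rho)$ and each $h\ge C$ a \emph{cutoff of width $h$}. This is a function $\eta\in\C$ with values in $[0,1]$ which equals $1$ on $B(x,\rho)$, vanishes with its gradient outside $\Omega=B(x,\rho+h)$, and satisfies \eqref{eq:CS} with $\lambda=1$.

\section{The $L^2$ theory}

A function $u:I\to\Floc$ is a \emph{solution} in $I\times B$ if $\phi u\in L^2(I;\F)$ for every $\phi\in\C$ of bounded support, and
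\[
\frac{d}{dt}\int uf=-Q_t(u,f)
\]
in the sense of distributions for every $f\in\F$ vanishing outside $B$. Constants are solutions. By Lions' theorem, each $h\in L^2$ is the value at time $s$ of a unique global solution $u(t)=U(t,s)h$ lying locally in $L^2(dt;\F)\cap H^1(dt;\F^*)$. After time is reversed, the adjoints $U(t,s)^*$ solve an equation of the same kind, so all our results apply to them as well.

For $y\in X$ we put
\[
\|f\|_{(y)}=V(y,1)^{1/2}\,\|e^{|\cdot-y|}f\|_2 .
\]
A function with $\|f\|_{(y)}\le1$ plays the part of a point mass at $y$.

\begin{lemma}\label{lem:Davies}
There is $\delta\in(0,1/2]$ such that, for $r\ge1$, $y\in X$, $\varpi=e^{\pm\delta|\cdot-y|/r}$ and $u=U(\cdot,s)h$,
\[
\|\varpi u(t)\|_2^2+\int_s^t\|\varpi\nabla u\|_2^2\le Ce^{2(t-s)/r^\beta}\|\varpi h\|_2^2 .
\]
If $\|h\|_{(y)}<\infty$, then $\int u(t)=\int h$.
\end{lemma}

\begin{proof}
Let $\psi=\pm\delta\sum_i\min\{|x_i-y|/r,k\}\pi_i$, and put $\N(f)^2=\|\nabla f\|_2^2+r^{-\beta}\|f\|_2^2$. For small $\delta$, Hypothesis \ref{hyp:calculus} and \eqref{eq:CS} with $s=r$ give
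\[
\|e^{-\psi}\nabla(e^{\psi}f)-\nabla f\|_2\le C\delta\N(f),
\]
and likewise for $-\psi$. Therefore
\begin{equation}\label{eq:twist}
|Q_t(e^{-\psi}f,e^\psi g)-Q_t(f,g)|\le C\delta\N(f)\N(g).
\end{equation}
If $2C\delta\le\kappa$, the function $f=e^\psi u$ satisfies $\frac d{dt}\|f\|_2^2+\kappa\N(f)^2\le2r^{-\beta}\|f\|_2^2$. Since $\|e^\psi\nabla u\|_2\le C\N(f)$, the estimate follows from Gr\"onwall's lemma upon letting $k\to\infty$. For the last assertion, test the equation against a cutoff of width $k$ for $B(y,k)$. The energy of the cutoff grows polynomially in $k$, while that of $u$ outside $B(y,k-1)$ decays exponentially.
\end{proof}

Given a point $(t_0,x)$, put
\[
Z(r)=(t_0-r^\beta,t_0+r^\beta)\times B(x,r),\qquad E(r)^2=\frac1{V(x,r)}\iint_{Z(r)}|\nabla u|^2 .
\]

\begin{lemma}\label{lem:Poincare}
There is $C_1>1$ such that, if $r\ge1$ and $u$ is a solution in $Z(C_1r)$, then for some number $c_r$,
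\[
\avg_{B(x,r)}|u(t)-c_r|^2\le CE(C_1r)^2\qquad\text{whenever }|t-t_0|<r^\beta.
\]
\end{lemma}

\begin{proof}
Let $\chi$ be attached to $B(x,r)$ by Hypothesis \ref{hyp:geometry}, and write $V=V(x,r)$ and $E=E(C_1r)$. Since $\int|\nabla\chi|^2\le Cr^{-\beta}V$, the equation shows that $\int\chi u/\int\chi$ varies by at most $CE$ over the time interval in question. Let $c_r$ be one of its values and put $z=u-c_r$. By the Poincar\'e inequality,
\[
\int_{|t-t_0|<r^\beta}\int_{B(x,C_0r)}\left(|\nabla z|^2+r^{-\beta}z^2\right)\le CVE^2 .
\]
The inner integral dominates a constant times $|\frac d{dt}\int\chi^2z^2|=2|Q_t(z,\chi^2z)|$. Hence $\int\chi^2z^2\le CVE^2$ at every time.
\end{proof}

\section{A chain rule at large scales}\label{sec:chain}

We now consider a sequence, indexed by $n$, of spaces, gradients and coefficients which satisfy our hypotheses with the same constants, together with points $x_n$ and lengths $L_n\to\infty$. The index $n$ is usually suppressed, and all limits are taken as $n\to\infty$. We divide distances by $L_n$, times by $L_n^\beta$ and the measure by $V(x_n,L_n)$, and we put
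\[
D=L_n^{\beta/2}\nabla .
\]
The rescaled ball about $x_n$ is denoted by $B_r$. With $D$ in place of $\nabla$, the equation, G\r{a}rding's inequality, the Poincar\'e inequality and the integral estimates of Lemma \ref{lem:partition} keep their form. They now hold at every fixed scale once $n$ is large. The errors in \eqref{eq:Leibniz} and \eqref{eq:chain} become $|\nabla\phi||Df|$ and $|\nabla\phi||D\phi|$. One factor is not rescaled, and this is the source of our gain.

In this section $\|\cdot\|$ is the $L^2$ norm in space and time, and $\F$ carries the norm $(\|f\|_2^2+\|Df\|_2^2)^{1/2}$. We put
\[
W=L^2(\R;\F)\cap H^1(\R;\F^*),
\]
a Hilbert space whose norm dominates $\sup_t\|f(t)\|_2$. A \emph{cylinder} is a set $I\times B_r$ with $I$ and $r$ independent of $n$. A \emph{cutoff} $\eta$ is the product of a fixed smooth function of $t$, with values in $[0,1]$, and a spatial cutoff of fixed width. Then $\|\nabla\eta\|_\infty\to0$. If $f$ and $Df$ are bounded in $L^2$, then \eqref{eq:CS} shows that
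\begin{equation}\label{eq:cutoff}
\|fD\eta\|\text{ is bounded, and }\|fD\eta\|\to0\text{ if }\|f\|\to0 .
\end{equation}

A sequence $u=u_n$ is \emph{admissible} on a cylinder $Z$ if it consists of solutions in $Z$, and $u$ and $Du$ are bounded in $L^2(Z)$. Fix such a sequence and a cylinder $Z'$ which is strictly smaller than $Z$ in space and at both ends in time. Multiplying by a cutoff and using the equation and \eqref{eq:cutoff}, we may assume that $u$ is supported in $Z$, is bounded in $W$, and is a solution in $Z'$.

\begin{lemma}\label{lem:split}
Along a subsequence, $u=v+w+e$, where $v$, $w$ and $e$ are bounded in $W$, $v$ is a smooth function of $t$ with values in a finite-dimensional subspace of $\C$, and
\[
\|e\|_W+\|w\|+\|wDv\|+\iint|\partial_tv|\,w^2+\|\nabla v\|_\infty\longrightarrow0 .
\]
\end{lemma}

\begin{proof}
Let $S_ju$ be the mollification in time, at scale $j^{-\beta}$, of $M_{1/j}u$. By Lemma \ref{lem:partition} and duality, $M_{1/j}$ is uniformly bounded on $\F$ and on $\F^*$, and it maps $\F^*$ to $L^2$ with norm at most $Cj^{\beta/2}$. Hence
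\[
\|S_ju\|_W\le C\|u\|_W,\qquad\|u-S_ju\|\le Cj^{-\beta/2}\|u\|_W .
\]
Pass to a subsequence along which all the inner products $\langle S_iu,S_ju\rangle_W$ converge. Their limits form the Gram matrix of a bounded sequence $(\xi_j)$ in a Hilbert space. Let $\xi$ be a weak cluster point of this sequence. By Mazur's lemma, for each $k$ some finite convex combination of the $\xi_j$ with $j\ge k$ lies within $1/k$ of $\xi$. Let $T_k$ be the same combination of the $S_j$. For $l\ge k$,
\[
\lim_n\|T_lu-T_ku\|_W\le\frac2k,\qquad\|u-T_lu\|\le Cl^{-\beta/2}\|u\|_W .
\]
Put $v=T_ku$, $w=u-T_lu$ and $e=T_lu-T_ku$.

Fix $k$. The function $v$ is a combination of functions $\pi_i$ at finitely many scales. The number of terms, the coefficients and their time derivatives are bounded independently of $n$. By Lemma \ref{lem:partition} there is $K_k$ such that, for each small $s>0$ and all large $n$,
\[
|\partial_tv|\le K_k,\qquad|\nabla v|\le K_kL_n^{-\theta},\qquad\|wDv\|\le K_k\left(s^\theta\|Dw\|+s^{-\beta/2}\|w\|\right).
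\]
Choosing first $s$ small, then $l$ large and then $n=n_k$ large, we make the sum in the statement at most $3/k$.
\end{proof}

We work along this subsequence, with all cutoffs and cylinders inside $Z'$. Note that $\|u-v\|\to0$. If $F$ is smooth and $F',F'',\dots$ are bounded, we define
\[
F[u]=F(v)+F'(v)w .
\]

\begin{lemma}\label{lem:chain}
In $L^2(Z')$, and for every cutoff $\eta$,
\begin{gather*}
F[u]=F(v)+o(1)=F(u)+o(1),\qquad DF[u]=F'(v)Du+o(1),\\
F[u]D\eta=F(v)D\eta+o(1),\qquad D(\eta F[u])=\eta F'(v)Du+F(v)D\eta+o(1).
\end{gather*}
\end{lemma}

\begin{proof}
The first statement is clear. By Hypothesis \ref{hyp:calculus},
\[
|DF[u]-F'(v)(Dv+Dw)|\le C_F\left(|\nabla v|(|Dv|+|Dw|)+|w||Dv|\right).
\]
The right side and $De$ tend to zero in $L^2$, which gives the second statement. The third follows from \eqref{eq:cutoff} applied to $w$, and the fourth from \eqref{eq:Leibniz}.
\end{proof}

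The next proposition replaces the fact that a convex function of a solution is a subsolution. In inequalities between functions of $t$, the symbol $o(1)$ denotes a term tending to zero in $L^1(dt)$.

\begin{proposition}\label{prop:convex}
Let $\Phi$ be smooth and convex, with $\Phi'',\Phi''',\dots$ bounded, and put
\[
J=\Phi(v)+\Phi'(v)w+\tfrac12\Phi''(v)w^2 .
\]
For every cutoff $\eta$, we have $\int\eta^2|J-\Phi(v)|\,dx\to0$ in $L^2(dt)$ and
\begin{multline}\label{eq:convex}
\frac d{dt}\int\eta^2J+\kappa\int\eta^2\Phi''(v)|Du|^2\\
\le\int\Phi(v)\,\partial_t\eta^2+2C_0\int\eta|D\eta||\Phi'(v)||Du|+o(1).
\end{multline}
\end{proposition}

\begin{proof}
The first assertion holds because $\|v(t)\|_2$ and $\|w(t)\|_2$ are bounded and $\|w\|\to0$. Put $p=\Phi'[u]$. Formally,
\[
\partial_tJ=p\,\partial_t(v+w)+\tfrac12\Phi'''(v)w^2\partial_tv,
\]
and the integrated form of this identity is justified by mollifying $w$ in time. The sequence $\eta^2p$ is bounded in $L^2(dt;\F)$, so its pairing with $\partial_te$ is $o(1)$. Using the equation and Lemmas \ref{lem:split} and \ref{lem:chain}, we find
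\begin{multline*}
\frac d{dt}\int\eta^2J=\int\Phi(v)\,\partial_t\eta^2-\int\eta^2\Phi''(v)\,ADu\cdot Du\\
-2\int\eta\,\Phi'(v)\,ADu\cdot D\eta+o(1).
\end{multline*}
It remains to localize G\r{a}rding's inequality. With $q=ADu\cdot Du-\kappa|Du|^2$, we must show that the negative part of $\int\eta^2\Phi''(v)q\,dx$ is $o(1)$.

Given $\epsilon>0$ and $\lambda\ge1$, put $\psi=(\Phi''+\epsilon)^{1/2}$ and
\[
F_1(s)=\lambda^{-1}\psi(s)\sin\lambda s,\qquad F_2(s)=\lambda^{-1}\psi(s)\cos\lambda s .
\]
Then $F_1'^2+F_2'^2=\Phi''+\epsilon+\lambda^{-2}\psi'^2$. By Lemma \ref{lem:chain},
\[
\limsup\|D(\eta F_i[u])-\eta F_i'(v)Du\|\le K/\lambda ,
\]
where $K$ does not depend on $\lambda$. Apply Hypothesis \ref{hyp:Garding} to $\eta F_1[u]$ and to $\eta F_2[u]$, and add. This shows that the negative part in question has $L^1(dt)$ norm at most $K_\epsilon/\lambda+K'\epsilon$ in the limit, with $K'$ independent of $\epsilon$ and $\lambda$. Now let $\lambda\to\infty$ and then $\epsilon\to0$.
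\end{proof}

\section{Regularity of solutions}

We keep the setting of the last section. We say that $f\le a$ \emph{in the limit} on a cylinder if $(f-a)_+\to0$ in $L^2$ there, and similarly for lower bounds. The constants in this section may depend on the cylinders. They do not depend on the sequence, on its bounds, or on the functions $F$ and $G$. A conclusion which does not mention $v$ holds for the whole sequence, because Lemma \ref{lem:split} applies to every subsequence.

\begin{lemma}\label{lem:Caccioppoli}
Let $G$ be smooth, with $G''$ compactly supported and $GG''\ge0$. Let the cylinder $Z^0$ contain $Z^1=I\times B_r$ with a margin $h\le1$ in space and time, and put $Y=\limsup\iint_{Z^0}G(u)^2$. Then
\[
\limsup\iint_{Z^1}G'(v)^2|Du|^2\le Ch^{-\beta}Y,
\]
and $\int_{B_r}G(v)^2\,dx\le Ch^{-\beta}Y+o(1)$ on $I$. The constant $C$ is independent of $h$.
\end{lemma}

\begin{proof}
Take $\Phi=G^2/2$, so that $\Phi''\ge G'^2$. By \eqref{eq:convex} and Young's inequality,
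\begin{multline}\label{eq:Cacc}
\frac d{dt}\int\eta^2J+\frac\kappa2\int\eta^2G'(v)^2|Du|^2\\
\le C\int G(v)^2|D\eta|^2+\frac12\int G(v)^2\partial_t\eta^2+o(1).
\end{multline}
Write $\mathcal E(Z)=\limsup\iint_ZG'(v)^2|Du|^2$, which is finite. Let $Z^a\subset Z^b$ be intermediate cylinders with margin $h'$, and let $\eta$ be a cutoff between them. Applying \eqref{eq:CS} to $G[u]$ with $s=\epsilon h'$, we get
\begin{equation}\label{eq:absorb}
\limsup\iint G(v)^2|D\eta|^2\le C\epsilon^{2\theta}\mathcal E(Z^b)+C_\epsilon h'^{-\beta}Y .
\end{equation}
For a suitable $\epsilon$, integration of \eqref{eq:Cacc} gives $\mathcal E(Z^a)\le\frac12\mathcal E(Z^b)+Ch'^{-\beta}Y$. By the standard iteration \cite[Lemma 6.1]{Giusti}, $\mathcal E\le Ch^{-\beta}Y$ on the cylinder midway between $Z^1$ and $Z^0$. For the second estimate, take $\eta$ between $Z^1$ and this cylinder, integrate \eqref{eq:Cacc} up to time $t$, and use \eqref{eq:absorb}.
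\end{proof}

\begin{lemma}\label{lem:bounded}
Let $F\ge0$ be smooth and convex, with $F''$ compactly supported. Let the cylinder $Z^\infty$ be strictly smaller than $Z^0$, and put $Y=\limsup\iint_{Z^0}F(u)^2$. Then $F(u)\le CY^{1/2}$ in the limit on $Z^\infty$.
\end{lemma}

\begin{proof}
Let the cylinders $Z^j$ decrease to $Z^\infty$ with margins $c2^{-j}$. Given $k>0$, put $k_j=(2-2^{-j})k$. Choose smooth convex non-decreasing functions $\Psi_j$, with $\Psi_j''$ compactly supported, such that
\[
\left(s-\tfrac12(k_j+k_{j+1})\right)_+\le\Psi_j(s)\le(s-k_j)_+ .
\]
Put $G_j=\Psi_j\circ F$ and $Y_j=\limsup\iint_{Z^j}G_j(u)^2$. Then $G_{j+1}\le G_j\le F$, and $G_j\ge2^{-j-2}k$ wherever $G_{j+1}\ne0$. It suffices to show that $Y_j\to0$ when $k>CY^{1/2}$, and we may assume that no $Y_j$ vanishes.

Let $f=\eta G_{j+1}[u]$, where $\eta$ is a spatial cutoff equal to $1$ on $Z^{j+1}$ whose width is half the margin. We restrict attention to the time interval of $Z^{j+1}$. By Lemmas \ref{lem:chain} and \ref{lem:Caccioppoli} and by \eqref{eq:CS},
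\[
\limsup\left(\|f\|^2+\|Df\|^2\right)\le C2^{\beta j}Y_j .
\]
The function $f$ vanishes wherever $G_{j+1}(v)$ does. Hence, by Chebyshev's inequality and Lemma \ref{lem:Caccioppoli}, the set $\{f(t)\ne0\}$ has measure at most
\[
a_j=C2^{(2+\beta)j}Y_j/k^2
\]
for all $t$ outside a set whose measure tends to zero. The exceptional times do not contribute to $\limsup\|f\|$, because $\|f(t)\|_2$ is bounded. At the other times, Lemma \ref{lem:partition} gives, for each fixed $s\in(0,1]$,
\[
\|f(t)\|_2\le Cs^{\beta/2}\|Df(t)\|_2+Cs^{-\nu/2}a_j^{1/2}\|f(t)\|_2 .
\]
Taking $s^\nu$ to be a large multiple of $a_j$, we obtain $\|f(t)\|_2^2\le Ca_j^{\beta/\nu}\|f(t)\|_\F^2$. This is trivially true if that choice would make $s>1$. Consequently
\[
Y_{j+1}\le C^{j+1}(Y_j/k^2)^{\beta/\nu}Y_j,
\]
and so $Y_j\to0$ when $Y_0/k^2$ is small enough \cite[Lemma 7.1]{Giusti}.
\end{proof}

\begin{lemma}\label{lem:growth}
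Let $u$ be admissible on $I\times B_{4C_0r}$, with $u\ge0$ in the limit there. Let $I_1$ and $I_2$ be compact intervals in the interior of $I$ with $\max I_1<\min I_2$. Suppose that $u\ge1$ on a subset of $I_1\times B_r$ of measure at least $a>0$. Then $u\ge\epsilon$ in the limit on $I_2\times B_r$, where $\epsilon>0$ depends only on $a$, the cylinders and the constants in the hypotheses.
\end{lemma}

\begin{proof}
Let $\epsilon$ be small and put $\lambda=\log(1/\epsilon)$. Choose a smooth convex $\Theta$ with $0\le\Theta'\le1$, $\Theta=0$ on $(-\infty,1]$ and $\Theta(y)\ge y-2$. Put
\[
F(s)=\Theta(-\log(s+\epsilon))\qquad\text{for }s\ge-\epsilon/2,
\]
and extend $F$ to a smooth convex function which is affine near $-\infty$. Then $F''\ge F'^2$ on $[-\epsilon/2,\infty)$. Also, $F=0$ on $[1/2,\infty)$, $F\le\lambda$ on $[0,\infty)$ and $F\ge\lambda-3$ on $(-\infty,\epsilon]$.

Apply Lemma \ref{lem:Caccioppoli} to a convex $G$ with $0\le G(s)\le s_-$ and $G'=-1$ on $(-\infty,-\epsilon/2]$. Here $Y=0$, so $Du\,1_{\{v<-\epsilon/2\}}\to0$ in $L^2$ on smaller cylinders. Therefore \eqref{eq:convex} with $\Phi=F$, followed by Young's inequality, gives
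\begin{equation}\label{eq:log}
\frac d{dt}\int\eta^2J+\frac\kappa2\int\eta^2F'(v)^2|Du|^2\le C\int|D\eta|^2+\int F(v)\,\partial_t\eta^2+o(1).
\end{equation}
Let $I'$ be a compact interval in the interior of $I$ which has $I_1$ and $I_2$ in its interior. Taking $\eta=1$ on $I'\times B_{3C_0r}$ in \eqref{eq:log}, we obtain
\[
\limsup\iint_{I'\times B_{3C_0r}}|DF[u]|^2\le C\lambda .
\]
Next let $\eta$ be a spatial cutoff of width $r$ for $B_r$, and put $b(t)=\int\eta^2J/\int\eta^2$. By the Poincar\'e inequality and the first assertion of Proposition \ref{prop:convex},
\begin{equation}\label{eq:mean}
\limsup\iint_{I'\times B_{3r}}|F(u)-b(t)|^2\le C\lambda .
\end{equation}
Since $F(u)=0$ on a subset of $I_1\times B_r$ of measure at least $a$, for large $n$ there is $t_1\in I_1$ with $b(t_1)\le C\sqrt\lambda$. By \eqref{eq:log}, $b(t)\le b(t_1)+C$ for all later $t\in I'$. As $F\ge0$, it follows from \eqref{eq:mean} that $F(u)$ has $L^2$ norm at most $C\sqrt\lambda$ on the part of $I'\times B_{3r}$ which lies after $I_1$. Lemma \ref{lem:bounded} now shows that $F(u)\le C\sqrt\lambda$ in the limit on $I_2\times B_r$.

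Fix $\lambda$ so large that $\lambda-3>C\sqrt\lambda$. Then the measure of $\{u\le\epsilon\}$ in $I_2\times B_r$ tends to zero. Since $u\ge0$ in the limit, this proves the lemma.
\end{proof}

We now return to a fixed space and to the original variables.

\begin{theorem}\label{thm:Holder}
Assume Hypotheses \ref{hyp:calculus}, \ref{hyp:geometry} and \ref{hyp:Garding}. There are $\sigma>0$ and $C$, depending only on the constants in the hypotheses, such that every solution in $Z(L)$ satisfies
\[
E(r)\le C(r/L)^\sigma E(L)\qquad\text{for }1\le r\le L .
\]
\end{theorem}

\begin{proof}
Consider first a sequence which is admissible on $(-1,1)\times B_1$ and satisfies $|u|\le1$ in the limit there. Put $\tau=1/(4C_0)$. Along a subsequence, one of the functions $1\pm u$ is at least $1$ on half of $[-3/4,-1/2]\times B_\tau$. By Lemma \ref{lem:growth}, $u$ lies in the limit in an interval of length $2\gamma$ on $(-\tau^\beta,\tau^\beta)\times B_\tau$, where $\gamma<1$ depends only on the constants in the hypotheses. This step may be repeated with $\tau L_n$ in place of $L_n$.

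Now take any solutions in $Z(L_n)$ with $L_n\to\infty$ and $E(L_n)=1$. After constants are subtracted, Lemma \ref{lem:Poincare} shows that they form an admissible sequence on $Z(L_n/C_1)$. Lemma \ref{lem:bounded}, with $|s|\le F(s)\le|s|+1$, shows that $|u|\le C$ in the limit on $Z(L_n/2C_1)$. Apply the preceding step $k$ times. Then apply Lemma \ref{lem:Caccioppoli} at the scale $\tau^kL_n$, with $G$ affine. Along a subsequence,
\[
\limsup E(\tau^kL_n/4C_1)\le C\gamma^k .
\]
Fix $k$ with $C\gamma^k<1/2$ and put $\tau_0=\tau^k/4C_1$. Since the sequence was arbitrary, there is $L_0$ such that $E(\tau_0L)\le\frac12E(L)$ for every solution and every $L\ge L_0$. The theorem follows by iteration, with volume doubling covering the intermediate scales and those below $L_0$.
\end{proof}

\section{Off-diagonal estimates}

We first express Theorem \ref{thm:Holder} as a statement about the values of a global solution.

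\begin{lemma}\label{lem:values}
Let $u=U(\cdot,s)h$, $T=t-s\ge1$, $L=T^{1/\beta}$ and $1\le r\le L$. Given $x\in X$, put
\[
\Gamma=V(x,L)^{-1/2}e^{3T/r^\beta}\|e^{-\delta|\cdot-x|/r}h\|_2 .
\]
There is a number $c_*$ with $|c_*|\le C\Gamma$ such that
\begin{equation}\label{eq:valuesA}
\avg_{B(x,\rho)}|u(t')-c_*|^2\le C(\rho/L)^{2\sigma}\Gamma^2
\end{equation}
for $1\le\rho\le L$ and $|t'-t|<\rho^\beta$, and
\begin{equation}\label{eq:valuesB}
\Big|\langle u(t),g\rangle-c_*\int g\Big|\le CL^{-\sigma}\Gamma\|g\|_{(x)} .
\end{equation}
Consequently,
\begin{equation}\label{eq:dual}
\|e^{\delta|\cdot-x|/r}U(t,s)^*g\|_2\le\frac{Ce^{3T/r^\beta}}{V(x,L)^{1/2}}\left(\Big|\int g\Big|+L^{-\sigma}\|g\|_{(x)}\right).
\end{equation}
\end{lemma}

\begin{proof}
Center the cylinders at $(t,x)$. Because $L/r\le T/r^\beta$, Lemma \ref{lem:Davies} gives $E(L)\le C\Gamma$ and $\avg_{B(x,L)}u(t')^2\le C\Gamma^2$. By Theorem \ref{thm:Holder} and Lemma \ref{lem:Poincare}, \eqref{eq:valuesA} holds with a number $c_\rho$ in place of $c_*$, and we may take $c_\rho=0$ for $\rho>L/C_1$. Comparing consecutive dyadic scales gives $|c_1-c_\rho|\le C(\rho/L)^\sigma\Gamma$. So \eqref{eq:valuesA} holds with $c_*=c_1$, and $|c_*|\le C\Gamma$.

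For \eqref{eq:valuesB} it suffices to show that
\[
\int e^{-2|z-x|}|u(t,z)-c_*|^2\,dz\le CV(x,1)L^{-2\sigma}\Gamma^2 .
\]
On $B(x,L)$ this follows by summing \eqref{eq:valuesA} over dyadic annuli. By Lemma \ref{lem:Davies}, the rest of the integral is at most $Ce^{-L}V(x,L)\Gamma^2$, and $V(x,L)\le CL^\nu V(x,1)$. Finally, \eqref{eq:dual} follows from \eqref{eq:valuesB} by taking the supremum over $h$.
\end{proof}

Under our hypotheses $U(t,s)$ need not have a locally bounded kernel, so we test it against functions localized at unit scale. We write
\[
\Xi(T,\rho)=\min\left\{\rho,\ (\rho^\beta/T)^{1/(\beta-1)}\right\}.
\]

\begin{theorem}\label{thm:Main}
Assume Hypotheses \ref{hyp:calculus}, \ref{hyp:geometry} and \ref{hyp:Garding}. Let $T=t-s\ge2$, $L=T^{1/\beta}$ and $x,y\in X$, and suppose that $\|f\|_{(y)}\le b$ and $\|g\|_{(x)}\le b$.
\begin{enumerate}
\item We have
\[
|\langle U(t,s)f,g\rangle|\le\frac{Ce^{-c\,\Xi(T,|x-y|)}}{V(x,L)}\left(\Big|\int f\Big|+\frac b{L^\sigma}\right)\left(\Big|\int g\Big|+\frac b{L^\sigma}\right).
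\]
\item For each $a\ge1$ there are $c_a>0$ and $T_0=T_0(a,b)$ such that
\[
\langle U(t,s)f,g\rangle\ge\frac{c_a}{V(x,L)}
\]
whenever $\int f=\int g=1$, $|x-y|\le aL$ and $T\ge T_0$.
\item If $\int f=1$, then $\|U(t,s)f\|_1\to1$ as $T\to\infty$, uniformly in $s$, $y$ and $f$ for fixed $b$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $t'$ be the midpoint of $s$ and $t$, and write
\[
\langle U(t,s)f,g\rangle=\langle U(t',s)f,U(t,t')^*g\rangle .
\]
Put $\rho=|x-y|$. By \eqref{eq:dual} and its counterpart for $U$, the first item holds with its leading factor replaced by
\[
\frac{C}{\sqrt{V(x,L)V(y,L)}}\exp\left(\frac{3T}{r^\beta}-\frac{\delta\rho}r\right),\qquad1\le r\le(T/2)^{1/\beta}.
\]
If $\rho\le CL$, take $r$ as large as possible. Otherwise take $r=\max\{1,(6T/\delta\rho)^{1/(\beta-1)}\}$. In either case the exponential is at most $Ce^{-c\,\Xi(T,\rho)}$. Since $V(x,L)\le C(1+\rho/L)^\nu V(y,L)$ and $\Xi(T,\rho)\ge\rho/L-1$, the first item follows.

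For the other two items, consider any sequence of data with $b$ fixed, $\int f=1$ and $T\to\infty$. Rescale about $y$ as in Section \ref{sec:chain}, so that $s=0$ and $t=1$, and put $u=V(y,L)U(\cdot,0)f$. In the rescaled measure $\int u(t)=1$. By \eqref{eq:dual}, for large $n$,
\begin{equation}\label{eq:tails}
\|e^{c|\cdot-y|}u(t)\|_2\le C\qquad\text{for }1/8\le t\le2,
\end{equation}
with $C$ independent of $b$. By the energy inequality, $u$ is admissible on $(1/8,2)\times B_k$ for every $k$. We claim that $u\ge0$ in the limit on these cylinders.

To see this, fix a small $\rho>0$. Let $\phi\ge0$ be a cutoff of width $\rho$ for $B_\rho$, normalized to have integral $1$, and put $z=U(\cdot,0)\phi$. Let $\|h\|_2=1$, and apply \eqref{eq:valuesA} and \eqref{eq:valuesB} to the adjoint solution $U(t,\cdot)^*h$ at the point $(0,y)$. They show that $\langle z(t),h\rangle=c_*+O(\rho^\sigma)$ and $\langle u(t),h\rangle=c_*+O(bL^{-\sigma})$. Thus
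\[
\|u(t)-z(t)\|_2\le C\rho^\sigma+CbL^{-\sigma}\qquad\text{for }1/8\le t\le2,
\]
and it is enough to prove the claim for $z$, with $\rho$ fixed.

Both $z$ and $Dz$ are bounded in $L^2((0,3)\times X)$. Moreover,
\[
\frac12\frac d{dt}\|z-\phi\|_2^2=-Q_t(z-\phi,z-\phi)-Q_t(\phi,z-\phi)\le C\|D\phi\|_2^2,
\]
so that $\|z(t)_-\|_2^2\le C_\rho t$. Apply \eqref{eq:Cacc} to $z$, with $G$ convex and $(s+\epsilon)_-\le G(s)\le s_-$. Let the spatial factor of $\eta$ be a cutoff of width $k$ for $B_k$, and let its time factor rise from $0$ to $1$ on $[\tau,2\tau]$ and stay equal to $1$ up to time $2$. Using \eqref{eq:CS} with $s=1$ for $G[z]$, we obtain
\[
\limsup\int_{2\tau}^2\int_{B_k}G(z)^2\le C_\rho\left(k^{-2\theta}+\tau\right).
\]
Letting $k\to\infty$, $\tau\to0$ and $\epsilon\to0$ proves the claim.

Next, apply \eqref{eq:valuesA} to $u$, with initial time $1/8$, on a cover of $B_k$ by balls of radius $\rho$. This gives
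\[
\|u(t')-u(1)\|_{L^2(B_k)}\le C_k\rho^\sigma\qquad\text{for }|t'-1|<\rho^\beta .
\]
Together with the claim, it shows that $u(1)_-\to0$ in $L^2(B_k)$ for every $k$. By \eqref{eq:tails}, $u(1)_-\to0$ in $L^1(X)$. As $\int u(1)=1$, this proves the third item.

Finally, by \eqref{eq:tails} there is $k\ge a+1$ such that $\int_{B_k}u(t)\ge1/2$ for $1/8\le t\le2$. Since $\|u(t)\|_2\le C$, we have $u\ge c'$ on a subset of $[1/4,1/2]\times B_k$ of measure at least $c'$, where $c'>0$ depends on $a$. By Lemma \ref{lem:growth}, $u\ge\epsilon_a$ in the limit on $[3/4,5/4]\times B_k$. Let $c_*$ be the number that Lemma \ref{lem:values} attaches to $u$ at $(1,x)$, again with initial time $1/8$. Averaging \eqref{eq:valuesA} over $t'$ gives $\liminf c_*\ge\epsilon_a-C_k\rho^\sigma$ for every small $\rho$. By \eqref{eq:valuesB},
\[
\liminf V(y,L)\langle U(t,s)f,g\rangle\ge\epsilon_a
\]
in the original variables. The sequence was arbitrary and $V(y,L)\le Ca^\nu V(x,L)$, so the second item follows.
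\end{proof}

\section{Super-semi-elliptic operators}

Let $a_{\alpha,\gamma}$ be real bounded measurable functions on $\R^d$, and let $H$ be the operator associated with the form
\[
Q(f,g)=\sum_{\substack{0<|\alpha:\m|\le1\\0<|\gamma:\m|\le1}}\int a_{\alpha,\gamma}(x)\,\partial^\alpha f\,\partial^\gamma g\,dx .
\]
With $S(\xi)=|\xi|^2+R(\xi)$, we assume that
\begin{equation}\label{eq:coercive}
Q(f,f)\ge\kappa\int S(\xi)|\hat f(\xi)|^2\,d\xi\qquad\text{for all }f\in C_0^\infty(\R^d).
\end{equation}
Since $S$ is comparable to $\sum_{0<|\alpha:\m|\le1}\xi^{2\alpha}$, this is Hypothesis \ref{hyp:Garding} for example (E). Theorems \ref{thm:Holder} and \ref{thm:Main} therefore apply for every $d$ and $\m$. Pointwise estimates require in addition some information below the unit scale, and this is what \eqref{eq:RS} provides. That estimate holds, for instance, in the following two cases:
\begin{itemize}
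\item the matrix $(a_{\alpha,\gamma})$ is symmetric and uniformly positive and $\mu<1$ \cite[Section 11.1]{RS};
\item $m_1=\dots=m_d$ and the top-order coefficients are uniformly continuous, with $d$ arbitrary \cite{AQ}.
\end{itemize}

\begin{theorem}\label{thm:PDE}
Suppose that $H$ satisfies \eqref{eq:coercive} and \eqref{eq:RS}. Then there are positive constants $C$ and $c$ such that
\[
|K_H(t,x,y)|\le C\min\{t^{-\mu},t^{-d/2}\}\exp\left(-ctS^{\#}\left(\frac{x-y}t\right)\right)
\]
for all $t>0$ and almost all $x$ and $y$. In particular, $e^{-tH}$ is bounded on $L^p$ uniformly in $t>0$ and $1\le p\le\infty$. For each $a$ and all sufficiently large $t$,
\[
K_H(t,x,y)\ge c_at^{-d/2}\qquad\text{almost everywhere on }\{|x-y|\le a\sqrt t\}.
\]
Moreover, $\|e^{-tH}\|_{1\to1}\to1$ as $t\to\infty$.
\end{theorem}

\begin{proof}
We have $\mu\le d/2$, $S^{\#}\le R^{\#}$ and $S^{\#}(z)\le|z|^2/4$. So for $t\le4$ the upper bound is contained in \eqref{eq:RS}. Let $t\ge4$, and choose $C_2\ge1$ such that $cR^{\#}(z)\ge2M+2$ for $|z|\ge C_2$, where $c$ and $M$ are as in \eqref{eq:RS}. If $|x-y|\ge C_2t$, then \eqref{eq:RS} gives
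\[
|K_H(t,x,y)|\le Ce^{-t}\exp\left(-\frac c2\,tR^{\#}\left(\frac{x-y}t\right)\right),
\]
which suffices. For the remaining region, write
\[
K_H(t,x,y)=\langle e^{-(t-2)H}f,g\rangle,\qquad f=K_H(1,\cdot,y),\quad g=K_H(1,x,\cdot).
\]
Since $R^{\#}$ grows superlinearly, $\|f\|_{(y)}$ and $\|g\|_{(x)}$ are uniformly bounded. By Lemma \ref{lem:Davies}, $\int f=\int g=1$. If $|x-y|\le C_2t$, then $\Xi(t-2,|x-y|)\ge|x-y|^2/(C_2t)$. All the assertions now follow from Theorem \ref{thm:Main}.
\end{proof}

\section{Operators on graphs}\label{sec:graphs}

Let $X$ be an infinite connected graph of bounded degree. Suppose that, for $|x-y|\le n$ in the graph distance, the $n$-step transition probabilities of the lazy simple random walk are bounded above and below by expressions of the form
\[
\frac{C}{V(x,n^{1/\beta})}\exp\left(-c\left(\frac{|x-y|^\beta}n\right)^{1/(\beta-1)}\right).
\]
For $\beta=2$ this is equivalent to volume doubling and the Poincar\'e inequality \cite{Delmotte}. For general $\beta$ it is equivalent to volume doubling, the Poincar\'e inequality with exponent $\beta$, and the cutoff Sobolev inequality $\mathrm{CS}(\beta,\theta)$ for some $\theta$ \cite{GT,BB}. The last condition provides $\theta$-H\"older cutoffs which satisfy the second inequality of Hypothesis \ref{hyp:geometry} on each ball of radius $s$, with the right side integrated over the doubled ball. Summing over a cover, and using bounded degree to pass from one step to $k_0$ steps, we see that Hypothesis \ref{hyp:geometry} holds for example (G).

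\begin{theorem}\label{thm:graph}
Let $X$ be as above. Let $c_t(x,y)=c_t(y,x)$ be real, bounded and measurable in $t$, and zero when $x$ and $y$ are more than $k_0$ steps apart. Assume that
\[
\sum_{x,y}c_t(x,y)(f(x)-f(y))^2\ge\kappa\sum_{x\sim y}(f(x)-f(y))^2
\]
for all $t$ and all finitely supported $f$, the second sum being over adjacent vertices. Then the fundamental solution $K$ of $\partial_tu(x)=\sum_yc_t(x,y)(u(y)-u(x))$ satisfies
\[
|K(t,x;s,y)|\le\frac{C}{V(x,T^{1/\beta})}\,e^{-c\,\Xi(T,|x-y|)}\qquad\text{for }T=t-s\ge2 .
\]
For each $a$ and all sufficiently large $T$,
\[
K(t,x;s,y)\ge\frac{c_a}{V(x,T^{1/\beta})}\qquad\text{when }|x-y|\le aT^{1/\beta}.
\]
Moreover, $\sup_y\sum_x|K(t,x;s,y)|\to1$ as $T\to\infty$.
\end{theorem}

\begin{proof}
Apply Theorem \ref{thm:Main} with $A(t,x)$ the diagonal matrix with entries $c_t(x,y)/2$, and with $f=1_{\{y\}}$ and $g=1_{\{x\}}$.
\end{proof}

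The upper bound passes to discrete time. It shows that dissipative difference schemes in divergence form are stable in the maximum norm, with no condition on the sign or the regularity of their coefficients.

\begin{corollary}\label{cor:powers}
Let $X$ be as above and let $H=\nabla^*A\nabla$, with $A$ real, bounded and independent of time. Suppose that $P=I-H$ satisfies $\|Pf\|_2^2\le\|f\|_2^2-\kappa\|\nabla f\|_2^2$ for all $f\in\ell^2$. Then
\[
|P^n(x,y)|\le\frac C{V(x,n^{1/\beta})}\,e^{-c\,\Xi(n,|x-y|)}\qquad\text{for }n\ge1,
\]
and so $\sup_n\|P^n\|_{\ell^\infty\to\ell^\infty}<\infty$.
\end{corollary}

\begin{proof}
The assumption implies Hypothesis \ref{hyp:Garding}. With $\psi$ and $\N$ as in the proof of Lemma \ref{lem:Davies}, put $H_\psi=e^\psi He^{-\psi}$. On a graph $\N(g)\le C\|g\|_2$, so \eqref{eq:twist} gives $\|(H_\psi-H)f\|_2\le C\delta\N(f)$ and $\N(H_\psi f)\le C\|H_\psi f\|_2\le C\N(f)$. It follows that, for $0<\epsilon\le1$,
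\begin{align*}
\|(I-H_\psi)f\|_2^2&\le\|f\|_2^2-\kappa\|\nabla f\|_2^2+C\delta\N(f)^2,\\
\|e^{2\epsilon H_\psi}f\|_2^2&\le\|f\|_2^2+C\epsilon\N(f)^2 .
\end{align*}
Fix $\epsilon$ small, and decrease $\delta$ if necessary. Then $\widetilde P=e^{2\epsilon H}P$ satisfies $\|e^\psi\widetilde Pe^{-\psi}\|_{2\to2}^2\le1+r^{-\beta}$. Now write
\[
P^n=e^{-\epsilon nH}\widetilde P^{\,n}e^{-\epsilon nH}.
\]
For $\epsilon n\ge1$, estimate the outer factors by \eqref{eq:dual} and optimize in $r$ as in the proof of Theorem \ref{thm:Main}. For the remaining $n$, the bound holds because $P$ has finite range.
\end{proof}

For a symmetric $H$ satisfying Hypothesis \ref{hyp:Garding}, the assumption of the corollary holds as soon as $\|H\|_{2\to2}<2$.

\begin{remark}
The coefficients must be real. When $\m=(1,\dots,1)$, the class of equations in (E) is invariant under dilations, so Theorem \ref{thm:Holder} contains the continuity theorem of Nash. That theorem is false for complex coefficients when $d\ge3$ \cite{Frehse}, and even for $d=1$ if the coefficients depend on time \cite{AEK}. The term $|\xi|^2$ in \eqref{eq:coercive} is needed as well: the singular solutions of \cite{Mazya,Davies1997} have real coefficients and, being homogeneous, persist at large scales.
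\end{remark}

\begin{remark}
For a Markov kernel, chaining extends a lower bound from the diffusive region to the whole Gaussian range. That argument is not available here, and we have not determined how far beyond the diffusive region the kernel stays positive. Nor does the proof give explicit constants, because $L_0$ in the proof of Theorem \ref{thm:Holder} is obtained by compactness.
\end{remark}

\begin{thebibliography}{99}
\bibitem{ARV} P. H. Alves, E. Randles and J. M. Valdovinos. Generalized Gaussian estimates and local limit theorems for discrete convolution powers of complex functions: The $d$-dimensional case. arXiv:2602.13437.
\bibitem{Aronson} D. G. Aronson. Bounds for the fundamental solution of a parabolic equation. \emph{Bull. Amer. Math. Soc.} 73 (1967).
\bibitem{AEK} P. Auscher, M. Egert and B. W. Kosmala. Singular solutions to parabolic equations in one space dimension. arXiv:2609.17351.
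\bibitem{AMT} P. Auscher, A. McIntosh and P. Tchamitchian. Heat kernels of second order complex elliptic operators and applications. \emph{J. Funct. Anal.} 152 (1998).
\bibitem{AQ} P. Auscher and M. Qafsaoui. Equivalence between regularity theorems and heat kernel estimates for higher order elliptic operators and systems under divergence form. \emph{J. Funct. Anal.} 177 (2000).
\bibitem{AL} M. Avellaneda and F.-H. Lin. Compactness methods in the theory of homogenization. \emph{Comm. Pure Appl. Math.} 40 (1987).
\bibitem{BB} M. T. Barlow and R. F. Bass. Stability of parabolic Harnack inequalities. \emph{Trans. Amer. Math. Soc.} 356 (2004).
\bibitem{Davies1995} E. B. Davies. Uniformly elliptic operators with measurable coefficients. \emph{J. Funct. Anal.} 132 (1995).
\bibitem{DaviesLong} E. B. Davies. Long time asymptotics of fourth order parabolic equations. \emph{J. Anal. Math.} 67 (1995).
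\bibitem{Davies1997} E. B. Davies. Limits on $L^p$ regularity of self-adjoint elliptic operators. \emph{J. Differential Equations} 135 (1997).
\bibitem{DeGiorgi} E. De Giorgi. Sulla differenziabilit\`a e l'analiticit\`a delle estremali degli integrali multipli regolari. \emph{Mem. Accad. Sci. Torino} (3) 3 (1957).
\bibitem{Delmotte} T. Delmotte. Parabolic Harnack inequality and estimates of Markov chains on graphs. \emph{Rev. Mat. Iberoamericana} 15 (1999).
\bibitem{DSC} P. Diaconis and L. Saloff-Coste. Convolution powers of complex functions on $\mathbb Z$. \emph{Math. Nachr.} 287 (2014).
\bibitem{Frehse} J. Frehse. An irregular complex valued solution to a scalar uniformly elliptic equation. \emph{Calc. Var. Partial Differential Equations} 33 (2008).
\bibitem{Giusti} E. Giusti. \emph{Direct Methods in the Calculus of Variations}. World Scientific, 2003.
\bibitem{Grigoryan} A. Grigor'yan. The heat equation on noncompact Riemannian manifolds. \emph{Mat. Sb.} 182 (1991).
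\bibitem{GT} A. Grigor'yan and A. Telcs. Harnack inequalities and sub-Gaussian estimates for random walks. \emph{Math. Ann.} 324 (2002).
\bibitem{Mazya} V. G. Maz'ya. Examples of nonregular solutions of quasilinear elliptic equations with analytic coefficients. \emph{Funct. Anal. Appl.} 2 (1968).
\bibitem{Moser} J. Moser. A Harnack inequality for parabolic differential equations. \emph{Comm. Pure Appl. Math.} 17 (1964).
\bibitem{MT} F. Murat and L. Tartar. $H$-convergence. In \emph{Topics in the Mathematical Modelling of Composite Materials}. Birkh\"auser, 1997.
\bibitem{MSC} M. Murugan and L. Saloff-Coste. Davies' method for anomalous diffusions. \emph{Proc. Amer. Math. Soc.} 145 (2017).
\bibitem{Nash} J. Nash. Continuity of solutions of parabolic and elliptic equations. \emph{Amer. J. Math.} 80 (1958).
\bibitem{NS} W. Niu and Z. Shen. Combined effects of homogenization and singular perturbations: Quantitative estimates. \emph{Asymptot. Anal.} 128 (2022).
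\bibitem{Ouhabaz} E. M. Ouhabaz. \emph{Analysis of Heat Equations on Domains}. Princeton University Press, 2005.
\bibitem{RSconv} E. Randles and L. Saloff-Coste. Convolution powers of complex functions on $\mathbb Z^d$. \emph{Rev. Mat. Iberoam.} 33 (2017).
\bibitem{RS} E. Randles and L. Saloff-Coste. Davies' method for heat-kernel estimates: An extension to the semi-elliptic setting. arXiv preprint, 2019.
\bibitem{SC} L. Saloff-Coste. A note on Poincar\'e, Sobolev, and Harnack inequalities. \emph{Internat. Math. Res. Notices} (1992).
\bibitem{Street} B. Street. Higher-order Gaussian bounds for maximally subelliptic boundary value problems. arXiv:2609.00245.
\bibitem{ER} A. F. M. ter Elst and D. W. Robinson. High order divergence-form elliptic operators on Lie groups. \emph{Bull. Austral. Math. Soc.} 55 (1997).
\bibitem{Thomee} V. Thom\'ee. Stability of difference schemes in the maximum-norm. \emph{J. Differential Equations} 1 (1965).
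\bibitem{Widlund} O. B. Widlund. Stability of parabolic difference schemes in the maximum norm. \emph{Numer. Math.} 8 (1966).
\end{thebibliography}

\end{document}
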